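\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cn}{\mathfrak C_n}
\newcommand{\kk}{\mathfrak K_k}
\newcommand{\qm}{\mathfrak q_m}
\newcommand{\q}{\mathrm q}
\newcommand{\f}{\mathrm f}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\dgr}{\mathrm d_{\mathrm{gr}}}
\newcommand{\da}{\mathrm d^{\diamond}}
\newcommand{\dn}{\mathrm d_{\nu}}
\newcommand{\BS}{\mathrm m_\infty}
\newcommand{\eps}{\varepsilon}
\newcommand{\cs}{c_\star}

\begin{document}
\title{\bf Random planar graphs converge to\\ the Brownian sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

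\begin{abstract}
We prove that the uniform connected planar graph on $n$ labelled vertices, with distances divided by a constant times $n^{1/4}$, converges to the Brownian sphere. Such a limit was known under the constraint that the graph is cubic.

The graph is close to its largest 3-connected component equipped with random edge lengths. This component also arises as the core of a quadrangulation with one weight for each colour class. We express first-passage percolation on the core as a finite-range modification of the distance in the quadrangulation. We then show that every such modification is asymptotically proportional to the original distance, outside an event of superpolynomially small probability.
\end{abstract}

\tableofcontents

\section{Introduction}

Le Gall~\cite{LG13} and Miermont~\cite{Mie13} proved that large uniform quadrangulations, once rescaled, converge to a random compact metric space called the Brownian sphere. The same limit has since been found for many families of planar maps, including general maps~\cite{BJM}, simple triangulations~\cite{AA} and, recently, irreducible quadrangulations~\cite{Fle} and non-separable maps~\cite{Stu26}.

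For planar \emph{graphs}, which are counted without an embedding, convergence to the Brownian sphere has to our knowledge been established only when all vertices have degree $3$. That result is due to Albenque, Fusy and Leh\'ericy~\cite{AFL} and, independently, to Stufler~\cite{Stu24}. We remove the constraint on the degrees.

\begin{theorem}\label{thm:main}
Let $\cn$ be uniform among the connected planar graphs with vertex set $\{1,\dots,n\}$. Let $\dgr$ be its graph distance and $\mu_n$ the uniform measure on its vertices. There is a constant $c_1\in(0,\infty)$ such that
\[
\Big(V(\cn),\frac{\dgr}{c_1n^{1/4}},\mu_n\Big)\xrightarrow[n\to\infty]{(d)}\BS
\]
for the Gromov--Hausdorff--Prokhorov topology, where $\BS$ is the Brownian sphere. The same holds for the largest connected component of a uniform planar graph on $\{1,\dots,n\}$.
\end{theorem}

The constant $c_1$ comes from a subadditive limit and is not explicit. Cubic graphs are exponentially rare among planar graphs, so the theorem of~\cite{AFL} is not a special case of ours; nor is it used in the proof.

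\medskip
Let us recall what was known about $\cn$. Gim\'enez and Noy~\cite{GN}, building on~\cite{BGW}, found the asymptotic number of planar graphs. Gim\'enez, Noy and Ru\'e~\cite{GNR} showed that $\cn$ has a giant 3-connected component, and Stufler~\cite{Stu23} obtained its local limit. On the metric side, Chapuy, Fusy, Gim\'enez and Noy~\cite{CFGN} proved that the diameter is $n^{1/4+o(1)}$. They left open the existence of a limit law for the radius or the profile at scale $n^{1/4}$.

In the cubic case the giant component is dual to a simple triangulation. Its scaling limit is known~\cite{AA}, and its skeleton decomposition gives access to the method of Curien and Le Gall~\cite{CLG} for modified distances. Without the degree constraint, the giant component is a 3-connected map with a weight per edge, and neither tool was available for this model.

\subsection*{General strategy of the proof and organization of the paper}

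\paragraph{Decomposition of planar graphs along their 3-connected components.}
For $\omega>0$, let $\kk$ be a random rooted 3-connected planar map with $k$ vertices, drawn with probability proportional to $\omega^{\#\mathrm{edges}}$. In Section~\ref{sec:graphs} we describe $\cn$ as a map $\kk$ of random size, for one particular $\omega$, with small pieces attached to its vertices and edges. The pieces attached to the edges act as random lengths. In Section~\ref{sec:quad} we find the same map $\kk$ inside a weighted quadrangulation, which is encoded by a labelled tree. Weighted maps were already used as a proxy for planar graphs in~\cite{CFGN,Stu23}.

\paragraph{Modification of distances in 3-connected maps.}
The two decompositions induce different distances on $\kk$, and the main task is to compare them. Let $\da$ be the distance in the vertex--face incidence graph. Given a law $\nu$, give the edges independent lengths of law $\nu$ and let $\dn$ be the resulting shortest-path distance.

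\begin{theorem}\label{thm:fpp}
Let $\omega>0$, and let $\nu$ be a law on $[1,\infty)$ with exponential tails. There is a constant $c_\nu\in(0,\infty)$ such that for all $\eps,A>0$, with probability $1-O(k^{-A})$,
\[
|\dn(y,z)-c_\nu\,\da(y,z)|\le\eps\,\da(y,z)+k^{\eps}\qquad\text{for all }y,z\in V(\kk).
\]
\end{theorem}

We do not cut $\kk$ itself into layers. Instead, Section~\ref{sec:local} treats arbitrary finite-range modifications of the distance in the quadrangulation, and Section~\ref{sec:fpp} shows that $\dn$ is one of them. The layers that we use are Krikun's~\cite{Kri}, read on the labelled tree. Defining a time constant from point to line, and reducing to finitely many starting points, are ideas of~\cite{CLG}, carried over to quadrangulations in~\cite{Leh}. The superpolynomial bound comes from finding one good scale among logarithmically many, in the spirit of~\cite{GM}. This bound allows us to condition on the total size at no cost, so that no coupling of dependent and independent lengths is needed.

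\paragraph{From the core to the scaling limit of random planar graphs.}
The number of vertices of the core fluctuates differently in the graph and in the quadrangulation. In Section~\ref{sec:core} we pass from one to the other by Wiener's Tauberian theorem; this is the common-core transfer method of Stufler~\cite{Stu26}. Section~\ref{sec:end} concludes with a projection of masses, as in~\cite{AW,AFL}, and gives the following joint statement.

\begin{theorem}\label{thm:joint}
Let $K_n$ be the largest 3-connected component of $\cn$, with its own graph distance $\dgr^{K_n}$ and the uniform measure $\mu_V$ on its vertices. There are constants $c_1,c_2,c_3\in(0,\infty)$ such that
\[
\Big(V(\cn),\frac{\dgr}{c_1n^{1/4}},\mu_n\Big),\qquad
\Big(V(K_n),\frac{\da}{c_2n^{1/4}},\mu_V\Big),\qquad
\Big(V(K_n),\frac{\dgr^{K_n}}{c_3n^{1/4}},\mu_V\Big)
\]
converge jointly in distribution to the same copy of $\BS$.
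\end{theorem}

\section{Preliminaries}

The letters $c,C$ denote positive constants that may change from line to line. Events indexed by $n$ are \emph{negligible} if their probability is $O(n^{-A})$ for every $A$. We write w.h.p.\ for ``with probability tending to $1$''.

\subsection{Definitions on graphs and maps}

Graphs are simple and labelled. Maps are planar and rooted. Quadrangulations may have multiple edges. They always carry a proper colouring in black and white, and are rooted at an edge. We write $\bullet(\q)$ and $\circ(\q)$ for the numbers of black and white vertices.

The \emph{diagonal} of a face joins its two black corners. The diagonals form a map, and this is Tutte's bijection. Its inverse sends a map $K$ to its vertex--face incidence map $I(K)$, whose graph distance is $\da$. If $K$ is 3-connected, then $I(K)$ is simple and each of its 4-cycles bounds a face~\cite{MS}. For such a $K$ we denote by $k$ and $E$ the numbers of vertices and edges. We write $\mu_V$ for the uniform measure on the vertices and $\mu_E$ for the law of a random end of a uniform edge.

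Let $T(x,w)$ count 3-connected maps by vertices and edges. The following facts come from the explicit formula of~\cite{MS}; see~\cite{BR,BGW}. Let $r(w)$ be the radius of convergence of $T(\cdot,w)$. Every $\omega>0$ corresponds to a unique $\theta>0$ with
\begin{equation}\label{eq:curve}
\omega=\frac{3}{4\theta(2+\theta)},\qquad x_c:=r(\omega)=\frac{\theta^3(2+\theta)}{1+2\theta}.
\end{equation}
Uniformly for $w$ near $\omega$, the series $T(\cdot,w)$ extends to a $\Delta$-domain, in which
\begin{equation}\label{eq:T}
T(x,w)=A_0(w)+A_2(w)X^2+A_3(w)X^3+O(X^4),\qquad X=\sqrt{1-x/r(w)},
\end{equation}
with $r$ and the $A_i$ analytic and $A_3(\omega)>0$. By the transfer and quasi-powers theorems~\cite{FS},
\begin{equation}\label{eq:tk}
t_k:=x_c^k\,[x^k]T(x,\omega)\sim\frac{A_3(\omega)}{\Gamma(-3/2)}\,k^{-5/2},
\end{equation}
and $\kk$ is w.h.p.\ \emph{typical}, meaning that $|E-\kappa k|\le k^{3/5}$, where $\kappa=-\omega r'(\omega)/r(\omega)$.

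Let $m_n\to\infty$, and let $\varphi$ be a continuous probability density. Random 3-connected maps $K_n$ form a \emph{smooth mixture} around $m_n$, with profile $\varphi$, if for every $L$
\[
\sum_{|k-m_n|\le Lm_n^{2/3}}\ \sum_{K:\,|V(K)|=k}\Big|\PP(K_n=K)-m_n^{-2/3}\varphi\Big(\frac{k-m_n}{m_n^{2/3}}\Big)\PP(\kk=K)\Big|\longrightarrow0 .
\]

\subsection{Gromov--Hausdorff--Prokhorov topology}

We refer to~\cite[Section~6]{Mie09} for this topology, abbreviated GHP. For a signed measure $\lambda$ on a metric space, let $\|\lambda\|$ be the supremum of $\int f\,d\lambda$ over the 1-Lipschitz functions bounded by $1$. Each of the following operations moves a measured metric space by $o(1)$ in the GHP distance: changing all distances by $o(1)$; changing the measure by $o(1)$ for $\|\cdot\|$; moving all points and their masses by $o(1)$ onto a subset.

Let $(\mathbf e,\mathbf Z)$ be the Brownian snake driven by a normalized excursion. With cyclic intervals of $[0,1]$, put
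\[
D^\circ(s,t)=\mathbf Z_s+\mathbf Z_t-2\max\big(\min\nolimits_{[s,t]}\mathbf Z,\ \min\nolimits_{[t,s]}\mathbf Z\big).
\]
Let $D^*$ be the largest pseudo-distance below $D^\circ$ that vanishes when $s$ and $t$ code the same point of the tree of $\mathbf e$. The Brownian sphere $\BS$ is the quotient of $[0,1]$ by $D^*$, with the image $\mu$ of Lebesgue measure, which has full support. We use two results of Le Gall.
\begin{itemize}
\item[(B1)] For $U,V$ independent and uniform, $D^*(U,V)$ has the law of $\mathbf Z_U-\min\mathbf Z$ \cite[Corollary~7.3]{LG13}.
\item[(B2)] Almost surely, $\sup_x\mu(B(x,\eps))=O(\eps^3)$ as $\eps\to0$ \cite[Corollary~6.2]{LG10}.
\end{itemize}

\subsection{Sums of independent pieces}

Let $S_k$ be a sum of $k$ independent copies of a nonnegative integer variable $\xi$ with $\PP(\xi=j)\sim cj^{-5/2}$. Gnedenko's local limit theorem~\cite[Theorem~4.2.1]{IL} states that
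\begin{equation}\label{eq:llt}
\sup_j\Big|k^{2/3}\PP(S_k=j)-\psi\Big(\frac{j-k\EE\xi}{k^{2/3}}\Big)\Big|\longrightarrow0
\end{equation}
for a $3/2$-stable density $\psi$. This density is bounded and uniformly continuous, and its Fourier transform has no zero.

Consider independent random pieces, among which $cn$ have sizes distributed as $\xi$. If an event $\cA$ does not involve these $cn$ pieces, then conditioning on the other ones gives
\begin{equation}\label{eq:split}
\PP(\cA,\ \text{total size}=n)\le Cn^{-2/3}\,\PP(\cA).
\end{equation}
To control all the pieces, we split them into two halves and apply~\eqref{eq:split} to each half.

\begin{lemma}\label{lem:mass}
Let $K_n$ be 3-connected maps with $O(n)$ vertices, such that the spaces $(V(K_n),n^{-1/4}\da)$ are relatively compact for the Gromov--Hausdorff topology. Put independent masses on some of the vertices and edges, with laws in a fixed finite set of integrable laws. Share the mass of each edge equally between its ends. The resulting measure $M_n$ satisfies $\EE\|M_n-\EE M_n\|=o(n)$.
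\end{lemma}
\begin{proof}
Partition $V(K_n)$ into a bounded number of cells of diameter at most $\eta$. Replacing a test function by a constant on each cell produces an error of expectation $O(\eta n)$. By the law of large numbers, the mass of each cell differs from its mean by $o(n)$ in $L^1$.
\end{proof}

\section{The 3-connected core of planar graphs}\label{sec:graphs}

\subsection{Decomposition into 3-connected components}

A \emph{network} is a connected graph with two ordered unlabelled poles, which becomes a 2-connected planar graph, or a single edge, when the poles are made adjacent. Let $D(x)$ be the exponential generating function of networks by non-pole vertices, and let $g_n$ be the number of connected planar graphs on $n$ vertices. We use the following results.
\begin{itemize}
\item[(G1)] \cite{BGW,GN} We have $g_n\sim cn^{-7/2}\rho^{-n}n!$ for some $\rho>0$. The numbers $x_c=\sum_n ng_n\rho^n/n!$ and $\omega=D(x_c)$ are finite and satisfy $x_c=r(\omega)$.
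\item[(G2)] \cite{GNR} The largest 3-connected component $K_n$ of $\cn$ has $\alpha n+O(n^{2/3})$ vertices in probability, where $\alpha\approx0.7346$. The largest connected component of a uniform planar graph on $n$ vertices has $n-O(1)$ vertices in probability.
\item[(G3)] \cite[Theorem~1.1]{CFGN} For every $\eps>0$, the event $\{\mathrm{diam}(\cn)>n^{1/4+\eps}\}$ is negligible.
\end{itemize}
In this section and in Section~\ref{sec:end}, $\omega$ is the value given by (G1).

A connected planar graph with a marked 3-connected component $K$ is obtained in a unique way by replacing each edge of $K$ by a network, and then attaching a vertex-rooted connected planar graph at every vertex (see~\cite{GNR}). The graph attached at a vertex of $K$ is a \emph{vertex piece}. A network, together with the graphs attached at its non-pole vertices, is an \emph{edge piece}. The size of a piece is its number of vertices, poles excluded, so that the sizes add up to the size of the graph.

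Give weight $\rho^j/j!$ to a piece of size $j$. The vertex pieces have total weight $x_c$, and the edge pieces have total weight $\omega$. Let $\PP^K$ be the law under which the pieces are independent and drawn proportionally to their weights.

By (G1), a vertex piece has size $j$ with probability $\sim cj^{-5/2}$. An edge piece has size $j$ with probability $O(j^{-5/2})$. Indeed, making its poles adjacent is an at most two-to-one map into the connected planar graphs on $j+2$ vertices that contain a prescribed edge, and these form a fraction $O(1/j)$ of all such graphs.

\subsection{Largest 3-connected component}

We embed and root $K_n$ uniformly at random and forget its labels.

\begin{proposition}\label{prop:graphcore}
Fix $L$. If $K$ has $k$ vertices and $|k-\alpha n|\le Ln^{2/3}$, then for every event $\cA$ concerning the pieces,
\begin{equation}\label{eq:domG}
\PP(K_n=K,\ \cA)\le C\,\PP(\kk=K)\,\PP^K(\cA,\ \text{total size}=n).
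\end{equation}
Moreover, every subsequence has a further subsequence along which $K_n$ is a smooth mixture around $\alpha n$.
\end{proposition}
\begin{proof}
Two 3-connected components share at most two vertices, and $\alpha>1/2$. So a component with $k$ vertices is the unique largest one. By Whitney's theorem, a labelled 3-connected planar graph gives $4E$ labelled rooted maps. Hence
\[
\PP(K_n=K,\ \cA)=\frac{t_k\,n!}{4E\,g_n\rho^n}\ \PP(\kk=K)\,\PP^K(\cA,\ \text{total size}=n).
\]
By~\eqref{eq:tk} and (G1), the first factor is bounded, and it converges to a positive constant uniformly over typical $K$. This proves~\eqref{eq:domG}.

Let $h_n(k,E)=\PP^K(\text{total size}=n)$, which is $O(n^{-2/3})$ by~\eqref{eq:split}. Suppose that $(k,E)$ and $(k',E')$ differ by at most $\delta n^{2/3}$. The two families of pieces can be coupled so that the unshared pieces have expected total size $O(\delta n^{2/3})$. Applying~\eqref{eq:llt} to the shared vertex pieces gives
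\[
n^{2/3}|h_n(k,E)-h_n(k',E')|\le o_\delta(1)+o_n(1).
\]
Thus for typical $K$ we may replace $h_n(k,E)$ by $h_n(k,\lfloor\kappa k\rfloor)$, while atypical maps contribute $o(1)$ in total. Furthermore $n^{2/3}h_n(k,\lfloor\kappa k\rfloor)$ is a bounded and asymptotically equicontinuous function of $(k-\alpha n)/n^{2/3}$. The Arzel\`a--Ascoli theorem provides a continuous limiting profile along a subsequence, and this profile has mass $1$ by (G2).
\end{proof}

\subsection{First results about the metric properties of the pieces}

Let $\nu_\star$ be the law of the distance between the poles of an edge piece under $\PP^K$. The distance that the whole graph induces on $V(K)$ is then $\mathrm d_{\nu_\star}$.

\begin{lemma}\label{lem:pole}
For $j\ge3$ we have $\nu_\star([j,\infty))\le2^{1-j}/x_c$.
\end{lemma}
\begin{proof}
Under $\PP^K$, a network with $i$ non-pole vertices has probability $x_c^i/(i!\,\omega)$. Take one whose poles are at distance at least $j$. Join the poles by an auxiliary edge, embed the result, and choose a face incident to that edge. Its boundary is a cycle with at least $j-1$ vertices other than the poles. Insert a new vertex in this face, join it to both poles and to any subset of those vertices, and erase the auxiliary edge.

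We obtain a network in which the new vertex is the only common neighbour of the poles, so the operation is injective. There are $i+1$ choices for the label of the new vertex. Therefore $x_c2^{j-1}\nu_\star([j,\infty))\le1$.
\end{proof}

\begin{lemma}\label{lem:diam}
If $k\le n$, then under $\PP^K$ all pieces have diameter at most $n^{1/5}$ w.h.p., uniformly in $K$.
\end{lemma}
\begin{proof}
The probability that some piece has size above $n^{3/4}$ is $O(n\cdot n^{-9/8})$. An edge piece of size $j\le n^{3/4}$ is a connected planar graph on $j+2$ vertices. So it has size $j$ and diameter above $n^{1/5}$ with probability at most $C\,\PP(\mathrm{diam}(\mathfrak C_{j+2})>n^{1/5})$. This vanishes if $j+2\le n^{1/5}$, and is otherwise negligible by (G3), because $n^{1/5}\ge j^{4/15}$. Vertex pieces are treated in the same way.
\end{proof}

\section{Weighted quadrangulations and their 3-connected core}\label{sec:quad}

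In Sections~\ref{sec:quad} to~\ref{sec:core}, $\omega>0$ is arbitrary and $\theta$ is given by~\eqref{eq:curve}.

\subsection{Labelled trees}

A \emph{labelled tree} is a rooted plane tree with integer labels $\ell$ that change by $-1$, $0$ or $1$ along each edge. Even labels are black and odd labels are white. Put $\Delta=1+\theta+\theta^2$ and
\[
p_\bullet=\frac{\theta^2}{2\Delta},\qquad p_\circ=\frac1{2\Delta},\qquad
a_c=p_\bullet(1-p_\bullet-2p_\circ),\qquad b_c=p_\circ(1-p_\circ-2p_\bullet).
\]
Then $a_c/b_c=x_c$. Write $p_h=p_\bullet$ for even $h$ and $p_h=p_\circ$ for odd $h$.

Let $\bP_h$ be the law of the following tree with root label $h$, generated in contour order. At a corner of label $j$, we create a new child of label $j'\in\{j-1,j,j+1\}$ with probability $p_{j'}$. Otherwise we return to the parent, or stop if we are at the root. This is a two-type Galton--Watson tree with geometric offspring. It is critical, because $1-2p_\bullet-2p_\circ=2\sqrt{p_\bullet p_\circ}$. A given tree has probability $a_c^{\#\text{black}}b_c^{\#\text{white}}/p_h$.

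The series $P(a,b)$ and $W(a,b)$ of trees with root label $0$ and $1$ satisfy
\[
P=a+P^2+2PW,\qquad W=b+W^2+2PW,
\]
and they equal $p_\bullet$ and $p_\circ$ at $(a_c,b_c)$. This positive system is irreducible and aperiodic, and its Jacobian has spectral radius $1$ at that point. By the Drmota--Lalley--Woods theorem~\cite[Section~VII.6]{FS}, $P(\cdot,b_c)$ and $W(\cdot,b_c)$ are $\Delta$-analytic with a square-root singularity at $a_c$. The same holds with the colours exchanged. Hence
\begin{equation}\label{eq:size}
\bP_h(\#\text{black}=m)\asymp m^{-3/2},\qquad\bP_h(\#\text{vertices}>N)\le CN^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:survival}
For $r\ge1$ we have $\bP_h(\min\ell\le h-r)\asymp r^{-2}$.
\end{lemma}
\begin{proof}
Let $u_k=\bP_k(\min\ell\le0)$, and let $m_{kj}=p_j/(1-p_{k-1}-p_k-p_{k+1})$, for $|j-k|\le1$, be the mean number of children of label $j$. Since the offspring is geometric, $u_k/(1-u_k)=\sum_jm_{kj}u_j$ for $k\ge1$. By criticality there is a positive 2-periodic sequence $\eta$ with $\sum_jm_{kj}\eta_j=\eta_k$. Then $v_k=u_k/\eta_k$ satisfies
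\[
m_{k,k+1}\eta_{k+1}(v_{k+1}-2v_k+v_{k-1})=u_k^2/(1-u_k).
\]
As $1-u_k\ge c$, the second difference of $v$ is of order $v_k^2$. Also $v_0>0$ and $v_k\to0$. The second difference of $f_k=A(k+1)^{-2}$ is of order $f_k^2/A$. So $v-f$ has no positive maximum if $A$ is large, and $f-v$ has none if $A$ is small. Exchanging the colours handles the other parity.
\end{proof}

\subsection{Scaling limit of weighted quadrangulations}

We recall the Cori--Vauquelin--Schaeffer bijection~\cite{CS}. The \emph{successor} of a corner is the next corner, in cyclic contour order, whose label is smaller by one. Draw an arc from each corner to its successor, and from the corners of minimal label to a new vertex $v_*$ of label $\min\ell-1$. This is a bijection from the labelled trees with root label $0$ or $1$ and at least one edge onto the rooted quadrangulations with a marked vertex $v_*$. The root of the tree is the end of the root edge that is farther from $v_*$. With $d$ the graph distance and $[u,v]$ a contour interval,
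\begin{equation}\label{eq:cvs}
d(u,v_*)=\ell(u)-\ell(v_*),\qquad d(u,v)\le\ell(u)+\ell(v)-2\min\nolimits_{[u,v]}\ell+2 .
\end{equation}
Let $\bP^m$ be the measure $p_\bullet\bP_0+p_\circ\bP_1$, conditioned on the tree having $m$ black vertices. Under $\bP^m$, given the quadrangulation $\q$ and the colour of $v_*$, the vertex $v_*$ is uniform in its colour class.

\begin{proposition}\label{prop:quad}
Let $\mu_\bullet$ be uniform on the black vertices of $\q$, and let $\mu_f$ be the law of the vertex at a random corner of a uniform face. There is $c'>0$ such that, under $\bP^m$, the space $(V(\q),d/(c'm^{1/4}),\mu_\bullet)$ converges in distribution to $\BS$, and $\|\mu_\bullet-\mu_f\|\to0$ in probability.
\end{proposition}
\begin{proof}
The tree is irreducible and critical, and its offspring has exponential moments. Given the colours, the label increments are independent, centred, bounded and not all zero. So Theorems~2 and~4 of~\cite{Mie08} apply, for either root label. They state that the heights and labels in depth-first order, divided by constant multiples of $m^{1/2}$ and $m^{1/4}$, converge jointly to $(\mathbf e,\mathbf Z)$. They also state that each colour has an asymptotically constant positive density along this order.

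The $i$-th vertex is first visited by the contour at time $2i+o(m)$. Until the next new vertex, the contour only visits ancestors at tree distance $o(m^{1/2})$. Their labels differ from that of the $i$-th vertex by $o(m^{1/4})$, since $\mathbf Z$ is a continuous function on the tree of $\mathbf e$. Hence the same convergence holds in contour order. In that order, each colour class is asymptotically distributed as Lebesgue measure. So are the edges of $\q$, which correspond to corners; and a uniform face can be coupled with an incident uniform edge.

We finish with Le Gall's re-rooting argument~\cite[Section~8]{LG13}. By~\eqref{eq:cvs}, the rescaled distances, seen as functions of two contour times, are tight. Any subsequential limit $D$ is a continuous pseudo-distance below $D^\circ$ that vanishes on the identifications of the tree of $\mathbf e$. So $D\le D^*$. The distance from a uniform edge to $v_*$ has the same law as its distance to an independent uniform vertex of the colour of $v_*$. In the limit, $D(U,V)$ thus has the law of $\mathbf Z_U-\min\mathbf Z$. By (B1) we get $D=D^*$, and both claims follow.
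\end{proof}

\subsection{Decomposition along a 3-connected core}

A \emph{filling} is a quadrangulation with a simple boundary of length $4$ and a distinguished black boundary vertex, subject to one condition. Orient the edges from black to white; the two boundary edges that have the interior on their left must have no parallel edge. A 3-connected map $K$ is a \emph{core} of $\q$ if $\q$ is obtained by gluing a filling into each face of $I(K)$. Thus there is one filling for each edge of $K$.

\begin{lemma}\label{lem:core}
Let $K$ be a core of $\q$.
\begin{enumerate}
\item[(i)] The distances $d$ and $\da$ agree on $V(I(K))$.
\item[(ii)] Two vertices of $K$ are adjacent in $K$ if and only if they have two distinct common neighbours in $\q$.
\item[(iii)] No simple 4-cycle of $\q$ has vertices of $K$ strictly on both of its sides.
\item[(iv)] If $K'$ is another core, then $V(K')$ is contained in $V(K)$ or in a single filling of $K$. Up to rooting, a core is determined by its vertex set, and hence by any three of its vertices.
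\end{enumerate}
\end{lemma}
\begin{proof}
By parity, a filling creates no shortcut between its boundary vertices, which gives (i). For (ii), a common neighbour outside $I(K)$ lies in a face containing both vertices, and two common neighbours in $I(K)$ form with them a 4-cycle, which bounds a face. The converse is clear.

The diagonals of a filling connect its two black boundary vertices. Indeed, the diagonal of the outer face has distinct white vertices on its two sides, so it is not a bridge. Any two vertices of a core are therefore joined by three internally disjoint paths of diagonals. Such paths can meet a 4-cycle of $\q$ only at its two black vertices. This proves (iii), and also the first claim of (iv), by considering the boundary of a filling.

Finally, the white vertices of $I(K)$ are those with at least three distinct neighbours in $V(K)$, and each edge of $I(K)$ is the leftmost of its parallel class. So $V(K)$ determines the core. Two cores with three common vertices have the same vertex set, by the first claim of (iv).
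\end{proof}

Let $F(a,b)$ count fillings by inner black and white vertices. Let $abG(a,b)$ count rooted quadrangulations by black and white vertices, the single edge included. Set
\[
x=a/b,\qquad y=bG^2,\qquad w=bF .
\]
Collapsing the 2-cycles of a filling leaves a simple quadrangulation of the square. If the latter has $i$ inner vertices, it has $i+1$ faces, and $2i+2$ of its edges may be blown up, each with weight $G$. So $w$ is the series of non-separable maps with at least two edges, with weight $y$ per non-root edge and $x$ per vertex off the root edge. The enumeration of maps by vertices and faces~\cite{Tut68,Arq}, the decomposition into blocks~\cite{Tut63}, and the decomposition into series, parallel and 3-connected parts~\cite{MS} then read
\begin{gather}
abG=PW(1-2P-2W),\label{eq:G}\\
G=1+y(1+x+xw),\label{eq:block}\\
y=w-\frac{xw^2}{1+xw}-\frac{w^2}{1+w}-\frac{T(x,w)}{x^2w}.\label{eq:net}
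\end{gather}
At $(a_c,b_c)$, equation~\eqref{eq:G} gives $G=4\Delta/((2+\theta)(1+2\theta))$. Equation~\eqref{eq:block} then gives $w=\omega$.

In the context of quadrangulations, $\PP^K$ denotes the law under which the fillings are independent and drawn proportionally to their weights at $(a_c,b_c)$. By Euler's formula, the quadrangulation $\q$ built from $K$ and fillings $\mathbf F$ satisfies
\begin{equation}\label{eq:weight}
a_c^{\bullet(\q)}b_c^{\circ(\q)}=b_c^2\,x_c^k\omega^E\,\PP^K(\mathbf F)=b_c^2\,t_k\,\PP(\kk=K)\,\PP^K(\mathbf F).
\end{equation}

Differentiating~\eqref{eq:G} and the equations for $P,W$ gives $\partial_a(abG)=W$ and $\partial_b(abG)=P$. So for $b=b_c$ and $a=a_c(1-\epsilon)$, the series $G$ is $\Delta$-analytic and has an expansion
\[
G=G_0+G_1\epsilon+\delta G\,\epsilon^{3/2}+O(\epsilon^2),\qquad\delta G>0 .
\]
The same holds for $y$ and, by~\eqref{eq:block}, for $w$. We denote their coefficients of $\epsilon^{3/2}$ by $\delta y$ and $\delta w$. Here $\delta w>0$, because $F$ dominates $G$ coefficientwise.

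Consequently a filling has $j$ inner black vertices with probability $\sim cj^{-5/2}$. Let $\sigma=a\partial_aw/w$ be the mean of this number. Let $\partial=a\partial_a+b\partial_b$, so that $\chi=\partial w/w<\infty$ is the mean number of faces of a filling. All these quantities are taken at $(a_c,b_c)$. Put $\beta=1+\kappa\sigma$.

The next identity will show that a giant core exists w.h.p. It is the counterpart of the re-rooting identities checked in~\cite{BFSS,AFL}.

\begin{lemma}\label{lem:massone}
We have $x_c\,\delta G=\chi\,A_3(\omega)\,\beta^{3/2}$.
\end{lemma}
\begin{proof}
Let $\Psi_w$ be the derivative in $w$ of the right side of~\eqref{eq:net} at $(x_c,\omega)$. For $b=b_c$ we have $X^2\sim\beta\epsilon$ in~\eqref{eq:T}. Since $\partial x=0$, we get from~\eqref{eq:net}
\[
\partial y=\Psi_w\,\partial w,\qquad\delta y=\Psi_w\,\delta w-A_3(\omega)\beta^{3/2}/(x_c^2\omega).
\]
We compute $\delta G\,\partial y-\partial G\,\delta y$ in two ways. From $y=bG^2$, it equals $y\,\delta G$. From~\eqref{eq:block}, it equals
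\[
x_cy\,(\delta w\,\partial y-\partial w\,\delta y)=x_cy\,\partial w\,A_3(\omega)\beta^{3/2}/(x_c^2\omega).\qedhere
\]
\end{proof}

\subsection{Largest core}

Let $\qm$ be a rooted quadrangulation with $m$ black vertices, drawn proportionally to $b_c^{\circ(\q)}$. The total weight $\sum_{\bullet(\q)=m}a_c^mb_c^{\circ(\q)}$ is equivalent to $b_c^2x_c\,\delta G\,m^{-5/2}/\Gamma(-3/2)$.

Fix $L,\eta>0$. Call a core of $\qm$ \emph{tame} if it is typical, if $|k-m/\beta|\le Lm^{2/3}$, if every filling has at most $m^{3/4}$ inner black vertices, and if the number $f$ of faces of $\qm$ satisfies $|f/E-\chi|\le\eta$. By Lemma~\ref{lem:core}(iv), for large $m$ there is at most one tame core. We root it uniformly.

\begin{proposition}\label{prop:quadcore}
The probability that $\qm$ has a tame core tends to $1$ as $m\to\infty$ and then $L\to\infty$. For every event $\cA$ concerning the fillings,
\begin{equation}\label{eq:domQ}
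\PP(K\text{ is the tame core},\ \cA)\le C\,\PP(\kk=K)\,\PP^K(\cA,\ \bullet(\q)=m).
\end{equation}
If $L\to\infty$ and $\eta\to0$ slowly enough with $m$, the tame core is a smooth mixture around $m/\beta$, whose profile $\varphi_0$ is a $3/2$-stable density.
\end{proposition}
\begin{proof}
The root can be placed on any of the $2f$ edges of $\q$, or on any of the $2E$ edges of $I(K)$. By double counting and~\eqref{eq:weight}, a tame configuration $(K,\mathbf F)$ has probability
\[
(1+o(1))\,\frac fE\cdot\frac{A_3(\omega)\beta^{5/2}}{x_c\,\delta G}\,\PP(\kk=K)\,\PP^K(\mathbf F)
=(1+O(\eta)+o(1))\,\beta\,\PP(\kk=K)\,\PP^K(\mathbf F),
\]
where we used~\eqref{eq:tk} and Lemma~\ref{lem:massone}. This gives~\eqref{eq:domQ}.

The number $\bullet(\q)-k$ is a sum of $E$ independent variables of mean $\sigma$. For typical $K$ with $k$ in the window, \eqref{eq:llt} yields
\[
\beta\,\PP^K(\bullet(\q)=m)=\Big(\frac m\beta\Big)^{-2/3}\Big(\varphi_0\Big(\frac{k-m/\beta}{(m/\beta)^{2/3}}\Big)+o(1)\Big),
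\qquad\varphi_0(u)=\beta\kappa^{-2/3}\psi(-\beta\kappa^{-2/3}u).
\]
Under $\PP^K$, w.h.p.\ no filling has more than $m^{3/4}$ inner black vertices, and the number of faces in each half of the fillings obeys the law of large numbers. By~\eqref{eq:split}, imposing the last two conditions of tameness changes the above probability by $o(m^{-2/3})$ only. Since $\varphi_0$ is a probability density, summing over $K$ proves the remaining claims.
\end{proof}

\begin{lemma}\label{lem:mixture}
The law of $\q$ under $\bP^m$ is at total variation distance $o(1)$ from a mixture of the laws of $\qm$ and $\mathfrak q_{m+1}$.
\end{lemma}
\begin{proof}
Summing over $v_*$, this law is proportional to
\[
a_c^{\bullet(\q)}b_c^{\circ(\q)}\big(\mathbf 1_{\bullet(\q)=m}\,{\circ(\q)}/b_c+\mathbf 1_{\bullet(\q)=m+1}\,(m+1)/a_c\big).
\]
Both the total mass and the mass of the second term are of order $m^{-3/2}$. Under $\bP^m$, the ratio $\circ(\q)/m$ converges in probability to a positive constant, by the density statement of~\cite{Mie08} recalled above. So it does for $\mathfrak q_{m+1}$, and hence for $\qm$. The bias in the first term is therefore asymptotically constant.
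\end{proof}

\section{Modification of distances in quadrangulations}\label{sec:local}

Let $\nu$ be as in Theorem~\ref{thm:fpp}, and give every pair of vertices an independent \emph{mark} of law $\nu$. Fix an even integer $R\ge2$. For $u,v$ at distance $1$ or $2$, let $\mathcal N(u,v)$ be the submap spanned by the vertices within distance $R$ of $u$ or $v$. It comes with the pair $\{u,v\}$, its marks, and its labels up to an even shift. Let $\Lambda(u,v)$ be the maximum of $3$ and of the degrees and marks in $\mathcal N(u,v)$.

A \emph{local cost} is a measurable function of $\mathcal N(u,v)$, with values in $[1,\infty]$, that is at most $\Lambda(u,v)^R$ when $u$ and $v$ are adjacent. A \emph{chain} is a sequence of vertices in which consecutive terms are at distance $1$ or $2$. Its cost is the sum of the costs of its steps.

We work under the unconditioned law $\bP_0$. Let $H=-\ell(v_*)$ be the distance from the root of the tree to $v_*$.

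\begin{theorem}\label{thm:local}
For every local cost there is $\cs\in[1/2,\infty)$ with the following property. For every $\eps\in(0,1/4)$, outside an event that is negligible in $n$, if $H\le n$ then:
\begin{itemize}
\item[(U)] some chain from the root to $v_*$ costs at most $(\cs+\eps)H+n^\eps$;
\item[(L)] if moreover $H\ge n^\eps$, every chain from the root to a vertex within distance $10$ of $v_*$ contains a vertex $u$ with $d(u,v_*)>10$, such that the part of the chain after $u$ costs at least $(\cs-\eps)\,d(u,v_*)$.
\end{itemize}
\end{theorem}

\subsection{Forests and their layer decomposition}

A \emph{forest} $\f$ is a sequence of labelled trees $\tau_i$ with root label $0$, indexed by an interval of $\mathbb Z$ or cyclically by $\mathbb Z/z\mathbb Z$. Random forests consist of independent trees of law $\bP_0$. The one indexed by $\mathbb Z$ is called the \emph{line}. A \emph{block} is a finite sequence of consecutive trees.

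List the corners tree by tree, a root with $j$ children having $j+1$ corners. Let $Q(\f)$ be formed by the arcs from the corners to their successors, when these exist. In the cyclic case we add $v_*$ as before. A single tree, seen as a cyclic forest, gives back its quadrangulation with the root edge doubled. This will not matter, since near the root we only use the bound $\Lambda^R$ on costs. The path obtained by iterating successors is a \emph{leftmost geodesic}. When started from a vertex, it starts from the first corner of that vertex.

\begin{lemma}\label{lem:deg}
In a random forest of $z$ trees, cyclic or not, the probability that some degree or mark exceeds $\lambda$ is at most $Cze^{-c\sqrt\lambda}$.
\end{lemma}
\begin{proof}
Given the past, a corner of label $h$ is followed by one of label $h-1$ with probability at least $c$. So the probability that, from a given position, $j$ corners of label $h$ occur before any corner of label $h-1$ is at most $Ce^{-cj}$. The same bound holds for the event that a given vertex has more than $j$ corners. The arcs arriving at a corner, or at $v_*$, come from at most two such runs. If none of these events occurs, all degrees are at most $3j^2$.

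By~\eqref{eq:size} and a union bound, the probability in the statement is at most $CzN^{-1/2}+CN^2e^{-c\sqrt\lambda}$ for any $N$. Take $N=e^{c\sqrt\lambda/4}$.
\end{proof}

The \emph{depth} of a vertex is minus the smallest label on its ancestral line, and $v_*$ has depth $-\ell(v_*)$. A \emph{$k$-exit} is a vertex of label $-k$ with no strict ancestor of label $-k$. The subtrees rooted at the $k$-exits form a forest $\f^{(k)}$, and $Z_k$ is their number. Let $\cG_k$ be generated by $\f$ deprived of the strict descendants of the $k$-exits, together with the marks between the remaining vertices. For even $k$, conditionally on $\cG_k$, the forest $\f^{(k)}$ with labels shifted by $k$ is again a random forest. In the line, we may index it from any $\cG_k$-measurable $k$-exit.

For even $k$, set $\pi_k=\bP_0(Z_k>0)$ and $\bar\pi_k=1-\pi_k$. By Lemma~\ref{lem:survival}, $\pi_k\asymp k^{-2}$. Starting from $z$ trees, and for even $k,l$,
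\begin{equation}\label{eq:branch}
\EE_z\big[\bar\pi_k^{\,Z_l}\big]=\bar\pi_{k+l}^{\,z},\qquad\EE_z[Z_l]\le Cz .
\end{equation}
The bound follows from the identity with $z=1$ and Fatou's lemma, which give $\EE_1Z_l\le\liminf_k\pi_{k+l}/\pi_k$.

Call a tree \emph{$s$-deep} if it contains the label $-s$. An arc ending at label $h$ passes only over corners of label larger than $h$. This has two consequences.
\begin{itemize}
\item[(F1)] The arcs leaving the corners of $\f^{(k)}$ are exactly those of $Q(\f^{(k)})$. All other arcs are $\cG_k$-measurable, and those which enter $\f^{(k)}$ end at the first corner of a $k$-exit. So, if $Z_k>0$, a path can pass from depth less than $k$ to depth at least $k$ only by arriving at a $k$-exit. The depth changes by at most $1$ along an edge.
\item[(F2)] An arc ending at a label larger than $-s$ does not pass over an $s$-deep tree.
\end{itemize}
Put $R_0=R+2$, and let $s\ge4R_0$ be even. A vertex is \emph{$s$-interior} if its depth lies in $[R_0,s-R_0]$. It is \emph{protected} by a block $J$ if, in addition, it belongs to $J$ and $J$ has at least $R_0$ $s$-deep trees on each side of its tree. An \emph{$s$-crossing} is a chain of $s$-interior vertices whose last label is at most $-s+R_0+1$. From (F1) and (F2) we deduce two further facts.
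\begin{itemize}
\item[(F3)] The cost of a step between $s$-interior vertices is $\cG_s$-measurable. If $\f=\tilde\f^{(k)}$ for a larger forest $\tilde\f$, this cost is the same in $Q(\f)$ and in $Q(\tilde\f)$. If both vertices are protected by $J$, it is the same in $Q(J)$ and in $Q(\f)$.
\item[(F4)] Suppose that a chain starts at an $s$-interior vertex, stays at depth at least $R_0$, and is stopped at its first label $\le-s+R_0+1$. Then it is an $s$-crossing, since it has not yet passed an $(s-R_0+1)$-exit.
\end{itemize}

\subsection{The time constant}

Let $J$ be the block of $2s^6+1$ trees centred at a given tree, and let $\gamma$ be the leftmost geodesic from the root of that tree. Then $\gamma(j)$ is a $j$-exit. Define
\[
X_s=\min\big(s^2,\ \text{least cost of an $s$-crossing from $\gamma(R_0)$ all of whose vertices are protected by $J$}\big).
\]
By (F3), $X_s$ is a function of $J$ and its marks.

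Let $\Omega_s$ be the event that each half of $J$ contains at least $3s^2$ $s$-deep trees, and that the degrees and marks of $Q(J)$ are at most $\log^5s$. Its complement is negligible in $s$, by Lemmas~\ref{lem:survival} and~\ref{lem:deg}. On $\Omega_s$, by (F2), every chain of $s$-interior vertices from $\gamma(R_0)$ with at most $s^2$ steps is protected, and its steps along edges cost at most $\log^{5R}s$ each.

\paragraph{Descent at scale $t$.}
Let $t$ be even and large, and let $y_0$ be a root. We build a chain through $jt$-exits $y_j$, with $y_j$ measurable for $\cG_{jt}$. Stage $j$ is \emph{regular} if $Z_{jt}>2t^6$. In that case let $X^{(j)}$ be the variable $X_t$ of the forest $\f^{(jt)}$ centred at $y_j$. Otherwise let $X^{(j)}$ be an auxiliary independent copy of $X_t$.

If the stage is regular and $X^{(j)}<t^2$, follow the leftmost geodesic for $R_0$ steps, then an optimal crossing chosen by a fixed rule, then a leftmost geodesic down to label $-(j+1)t$. In all other cases follow the leftmost geodesic for $t$ steps, or until $v_*$ is reached. The endpoint is $y_{j+1}$.

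By (F3), the $X^{(j)}$ are independent copies of $X_t$. A stage has at most $t^2+3R_0$ steps. If the edges of the geodesic parts cost at most $M\le t$ each, then a regular stage costs at most $X^{(j)}+3R_0M$, and any other stage costs at most $t^2$.

\begin{proposition}\label{prop:time}
As $s\to\infty$ through even values, $X_s/s$ converges in $L^1$ to a constant $\cs\in[1/2,\infty)$.
\end{proposition}
\begin{proof}
Let $t^2\le s\le t^4$. In the line, run $N=\lfloor s/t\rfloor$ stages of the descent and continue along a leftmost geodesic. Remove the first $R_0$ steps and stop as in (F4). This is an $s$-crossing from $\gamma(R_0)$ with at most $s^2$ steps. So on $\Omega_s$,
\begin{equation}\label{eq:subadd}
X_s\le\sum_{j<N}X^{(j)}+C(s/t+t)\log^{5R}s .
\end{equation}
Since $X_s\le s^2$, we get $\EE X_s/s\le\EE X_t/t+t^{-1/2}$ for large $t$. Iterating along $t,t^2,t^4,\dots$ gives $\limsup_s\EE X_s/s\le\EE X_t/t+2t^{-1/2}$. Hence $\EE X_s/s$ has a finite limit $\cs$. A step costs at least $1$ and lowers the label by at most $2$, so $\cs\ge1/2$.

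Now let $t$ be the least even integer $\ge s^{1/4}$. The sum in~\eqref{eq:subadd} has variance at most $st^3=o(s^2)$. Therefore $\EE(X_s/s-\cs)_+\to0$. Together with the convergence of the means, this gives convergence in $L^1$.
\end{proof}

\begin{lemma}\label{lem:geo}
There is $C_1$ such that, in the line, the event that $(\gamma(R_0),\dots,\gamma(m))$ costs more than $C_1m$ is negligible in $m$.
\end{lemma}
\begin{proof}
Let $t=2R_0+2$. For even $j$, let $\zeta_j$ be the cost of the two steps that follow $\gamma(j+R_0)$. By (F1), $\zeta_j$ is $\cG_{j+t}$-measurable and is a fixed function of $\f^{(j)}$ centred at $\gamma(j)$. So the $\zeta_j$ are independent and identically distributed along each residue class modulo $t$.

Outside an event of probability $Ce^{-c\lambda}$, the vertices involved in $\zeta_0$ are protected by the $\lambda$ trees on each side of the centre. By Lemma~\ref{lem:deg}, $\PP(\zeta_0>2\lambda^R)\le C\lambda e^{-c\sqrt\lambda}$. Thus $\zeta_0$ has all its moments, and Rosenthal's inequality concludes.
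\end{proof}

\subsection{Lower bound for the crossing of a layer}

We first show that the time constant applies simultaneously to many starting points.

\begin{lemma}\label{lem:line}
Fix $L,\eps>0$. In the line, w.h.p.\ as $s\to\infty$, every $s$-crossing that starts within distance $1$ of an $R_0$-exit of one of the trees $\tau_i$, $0\le i\le Ls^2$, costs at least $(\cs-\eps)s$.
\end{lemma}
\begin{proof}
Let $m=2\lfloor\delta s/2\rfloor$, where $\delta<1/2$ and $2C_1\delta<\eps/4$. Cover these trees by cells of $h=\lfloor\delta's^2\rfloor$ consecutive trees. Call an $R_0$-exit \emph{long} if it has a descendant of label $-m$. Given $\cG_{R_0}$, the exits are long independently, with probability $p\le Cm^{-2}$.

A tree has two long exits with probability at most $\EE\min(1,p^2Z_{R_0}^2)$, which is $o(p)$ by~\eqref{eq:branch} and dominated convergence. So a given cell has two long exits with probability at most $o(1)+C(\delta'/\delta^2)^2$. The probability that some cell does is at most $o(1)+CL\delta'/\delta^4$, which is small if $\delta'$ is small. Assume that no cell does.

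The following also hold w.h.p.
\begin{itemize}
\item At each of the boundedly many cell endpoints $i$, the event $\Omega_s$ holds and $X_s\ge(\cs-\eps/2)s$, for the block centred at $\tau_i$. This is Proposition~\ref{prop:time}.
\item Edges between $s$-interior vertices of the trees $\tau_i$, $|i|\le s^3$, cost at most $\log^{5R}s$. This is Lemma~\ref{lem:deg}.
\item From every $R_0$-exit of the trees $\tau_i$, $0\le i\le(L+2)s^2$, the leftmost geodesic down to label $-m$ costs at most $C_1m+o(s)$. Indeed there are at most $s^3$ such exits w.h.p., we apply Lemma~\ref{lem:geo} to $\f^{(R_0)}$, and the previous item handles the first $R_0$ steps.
\end{itemize}
Let $u$ be an $R_0$-exit in the cell $[i,i+h)$. The leftmost geodesic from $u$ reaches label $-m$ at the next corner with that label. If no long exit of the cell precedes $u$, the geodesic from the root of $\tau_i$ reaches the same corner. Otherwise neither $u$ nor any later exit of the cell is long, and the geodesic from the root of $\tau_{i+h}$ reaches that corner.

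Suppose that an $s$-crossing of cost less than $(\cs-\eps)s$ starts within distance $1$ of $u$. Go down the appropriate geodesic from its vertex $\gamma(R_0)$ to label $-m$, go back up to $u$, and follow the crossing. We obtain an $s$-crossing of cost less than $(\cs-\eps/2)s$. It has fewer than $s^2$ steps, so it is protected. This contradicts the first item.
\end{proof}

In a cyclic forest we must also rule out crossings that wind around. Fix $C_0$. Call a block $J$ \emph{short} if it has fewer than $R_0$ $s$-deep trees, or if $Q(J)$ contains a path of length at most $C_0s$, with labels larger than $-s$, from its first $s$-deep tree to its last one.

\begin{lemma}\label{lem:short}
Let $p(L,s)$ be the probability that a block of $Ls^2$ trees is short. Then $\lim_{L\to\infty}\limsup_{s\to\infty}p(L,s)=0$.
\end{lemma}
\begin{proof}
Call a tree \emph{fat} if it is $s$-deep, has at least $s^4$ black vertices, and has all its labels in $[-Bs,Bs]$. For a suitable $B$, a tree is fat with probability at least $cs^{-2}$, by~\eqref{eq:size} and the convergence of the labels to $\mathbf Z$. So with probability $1-o_L(1)$ the block has at least $cL\ge R_0$ fat trees. If it is also short, the path meets all of them, by (F2). By~\eqref{eq:cvs}, the map of any cyclic forest containing the block then has
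\begin{equation}\label{eq:ball}
\text{a ball of radius $Cs$ with at least $cLs^4$ black vertices,}
\end{equation}
where $c$ and $C$ do not depend on $L$.

We now plant the block in a single tree. For even $r$ we have $\pi_{2r}\le\bP_0(Z_r\ge\delta r^2)+\delta r^2\pi_r^2$. So $\bP_0(Z_r\ge\delta r^2)\ge cr^{-2}$ for some fixed small $\delta$. Let $r$ be the least even integer with $\delta r^2\ge Ls^2$. On the event $Z_r\ge\delta r^2$, take as our block the first $Ls^2$ trees of $\f^{(r)}$.

Let $A$ be large. By~\eqref{eq:size}, the block has at least $r^4/A$ black vertices with probability $1-o_A(1)$, and the whole tree has more than $Ar^4$ with probability $o_A(1)\,r^{-2}$. Hence, with $\bP_0$-probability at least
\[
r^{-2}\big(c\,p(L,s)-o_L(1)-o_A(1)\big),
\]
the number $m$ of black vertices of the tree lies in $[r^4/A,Ar^4]$ and~\eqref{eq:ball} holds.

After rescaling as in Proposition~\ref{prop:quad}, such a ball has radius at most $C_AL^{-1/2}$ and mass at least $c_A/L$. By that proposition and (B2), its conditional probability given $m$ tends to $0$ as $s\to\infty$ and then $L\to\infty$, uniformly over this range of $m$. The range itself has probability at most $C_Ar^{-2}$. Therefore $\limsup_L\limsup_sp(L,s)\le o_A(1)$, and we let $A\to\infty$.
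\end{proof}

For a cyclic forest, let $Y_s$ be the least cost of an $s$-crossing that starts within distance $1$ of an $R_0$-exit, with $\min\emptyset=\infty$. This variable is $\cG_s$-measurable.

\begin{proposition}\label{prop:layer}
For all $\eps,p>0$ there is $L_0$ with the following property. For every $L_1$, all large even $s$, and all $z\in[L_0s^2,L_1s^2]$, we have $\PP_z(Y_s<(\cs-\eps)s)\le p$.
\end{proposition}
\begin{proof}
Cut the cycle into six blocks $J_1,\dots,J_6$ of nearly equal lengths. Apply Lemma~\ref{lem:short} with $C_0=2\cs+1$ to the first $Ls^2$ trees of each of them. If $L$ is large and $L_0=6L$, then none of these sub-blocks is short, with probability at least $1-p/2$.

A crossing of cost less than $\cs s$, started near an exit of $J_i$, gives a path from that exit of length at most $C_0s$, with labels larger than $-s$. By (F2) this path cannot traverse $J_{i-1}$ or $J_{i+1}$. So the crossing is protected by $J_{i-2}\cup\dots\cup J_{i+2}$. By (F3) it is also a crossing, with the same cost, in a line that extends this block. We conclude by Lemma~\ref{lem:line}.
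\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

\paragraph{Upper bound.}
By Lemma~\ref{lem:deg} we may assume that all edges cost at most $M=\log^{5R}n$. Run the descent from the root to $v_*$, at an even scale $t\sim n^{\eps/6}$.

After a stage that is not regular, $Z$ survives $t^4$ further levels with conditional probability at most $2t^6\pi_{t^4}\le1/2$. Looking at every $t^3$-th such stage, we see that there are at most $t^3\log^2n$ of them, outside a negligible event. By Hoeffding's inequality, outside a negligible event,
\[
\sum_{j<N}X^{(j)}\le N\,\EE X_t+t^2\sqrt N\log n\qquad\text{for all }N\le n .
\]
There are $N\le H/t$ stages before the last one, and the last one costs at most $t^2$. Since $\EE X_t/t\to\cs$, and since $t^2\sqrt N\log n\le\eps tN/2+t^3\log^2n/\eps$, the total cost is at most $(\cs+\eps)H+Ct^5\log^2n$. This proves (U).

\paragraph{One scale.}
Since $\pi_k\asymp k^{-2}$, we can fix an even $\lambda\ge2/\eps$ such that $\bar\pi_{2r}/\bar\pi_{\lambda r}\le e^{-c/r^2}$ for all even $r$. Put
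\[
\Phi_r(z)=\bar\pi_{\lambda r}^{\,z}\,\mathbf 1_{z>0}.
\]
Let $r$ be a multiple of $2\lambda$, and let $\eta\in(0,\eps)$. Put $l=r-r/\lambda$, $s=2\lfloor\eta r/2\rfloor$ and $N=\lfloor(r-2r/\lambda)/s\rfloor$. In a cyclic forest, call layer $i<N$ \emph{cheap} if $Y_s(\f^{(is)})<(\cs-\eps)s$. Let $B_r\in\cG_l$ be the event that more than $\eps N$ layers are cheap.

We claim that for every $p>0$ there is $\eta$ such that, for all large $r$ and all $z\ge1$,
\begin{equation}\label{eq:lyap}
\EE_z\big[\mathbf 1_{B_r}\Phi_{r/\lambda}(Z_l)\big]\le p\,\Phi_r(z).
\end{equation}
By~\eqref{eq:branch}, the left side is at most $\bar\pi_{r+l}^{\,z}\le\bar\pi_{2r}^{\,z}\le e^{-cz/r^2}\Phi_r(z)$. This settles the case $z\ge Ar^2$, for some $A=A(p)$.

For $z\le Ar^2$ we have $\Phi_r(z)\ge e^{-CA}$. So it suffices to show that $\PP_z(B_r,\,Z_l>0)\le p':=pe^{-CA}$. Take $L_0$ from Proposition~\ref{prop:layer}, for the probability $\eps p'/3$. Distinguishing according to whether $Z_{is}$ is below, above or inside $[L_0s^2,L_1s^2]$, and using $l-is\ge r/\lambda$, we get
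\[
\PP_z(\text{layer $i$ is cheap},\ Z_l>0)\le L_0s^2\pi_{r/\lambda}+\frac{CAr^2}{L_1s^2}+\frac{\eps p'}3 .
\]
The first term is at most $CL_0\eta^2\lambda^2$. Choosing $\eta$ small, and then $L_1$ large, makes the right side at most $\eps p'$. Markov's inequality gives~\eqref{eq:lyap}.

\paragraph{Many scales.}
Let $r_j=r_0\lambda^j$, with $r_0\sim n^{\eps/2}$ even, and let $j_n$ be the largest index with $r_{j_n}\le n^\eps$. Fix an even $h\in[n^\eps,n+1]$. For $1\le j\le j_n$, let $B^j$ be the event $B_{r_j}$ for the forest $\f^{(h-r_j)}$. It belongs to $\cG_{h-r_{j-1}}$.

If $H\in\{h-1,h\}$, then $Z_{h-r_0}>0$ and $Z_h=0$. Given $\cG_{h-r_0}$, this has probability at most $\Phi_{r_0}(Z_{h-r_0})$. Applying~\eqref{eq:lyap} successively for $j=1,\dots,j_n$, we obtain
\[
\bP_0\big(H\in\{h-1,h\},\ B^1\cap\dots\cap B^{j_n}\big)\le p^{j_n}.
\]
Here $j_n\sim\eps\log n/(2\log\lambda)$, and $p$ is arbitrarily small while $\lambda$ is fixed. For any prescribed $A$ we can thus make the sum over $h$ smaller than $n^{-A}$.

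It remains to check that (L) holds when $H\in\{h-1,h\}$ and some $B^j$ fails. Put $k=h-r_j$, and consider a chain as in (L). For each $i<N$, take the part of the chain that follows its last visit to a depth less than $k+is+R_0$. Stop this part at its first label $\le-k-(i+1)s+R_0+1$. By (F1) and (F4), it is an $s$-crossing of $\f^{(k+is)}$ that starts within distance $1$ of an $R_0$-exit of this forest. It ends at depth less than $k+(i+1)s$, so these $N$ parts are disjoint. Their total cost is at least
\[
(1-\eps)N(\cs-\eps)s\ge(1-\eps)(1-2\eps)(\cs-\eps)\,r_j .
\]
The first vertex $u$ of the first part has a label within $1$ of $-k-R_0$. Hence $10<d(u,v_*)\le r_j$, by~\eqref{eq:cvs}. This is (L) with a constant multiple of $\eps$ in the cost, which suffices since $\eps$ is arbitrary.\qed

\section{Modification of distances in 3-connected maps}\label{sec:fpp}

\subsection{A local cost that reproduces first-passage percolation on the core}

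In a quadrangulation with a marked vertex $v_*$, call a vertex $u$ \emph{hidden} if $d(u,v_*)\le4$, or if some simple 4-cycle at distance $1$ or $2$ from $u$ separates $u$ from $v_*$.

This can be read off the labelled ball of radius $5$ around $u$. Indeed, $v_*$ is the only vertex without a neighbour of smaller label. The side of a cycle that contains $u$ is given by a shortest path from $u$ to the cycle. The side that contains $v_*$ is given by any descending edge at a lowest vertex of the cycle, because a descending path from there never returns to the cycle.

Take $R=8$, and define a local cost as follows.
\begin{itemize}
\item If $u$ and $v$ are adjacent, the cost is $\Lambda(u,v)^3$.
\item If $u$ and $v$ are black, not hidden, and have two distinct common neighbours, the cost is the mark of $\{u,v\}$. We call such a step a \emph{link}.
\item All other steps have infinite cost.
\end{itemize}

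\begin{lemma}\label{lem:rule}
Let $K$ be a core of $\q$ with $v_*\in V(K)$. Use the marks as the edge lengths of $K$.
\begin{enumerate}
\item[(i)] A path of $K$ that stays at distance more than $4$ from $v_*$ is a chain, and its cost equals its length.
\item[(ii)] A chain between $y,z\in V(K)$ costs at least $\dn(y,z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from Lemma~\ref{lem:core}(ii) and (iii).

For (ii), write $I=I(K)$. A vertex outside $I$ and within distance $2$ of $I$ is hidden: the boundary of its filling either contains $v_*$ or separates it from $v_*$. So a link either is an edge of $K$, or stays inside one filling, at distance at least $3$ from $I$.

Cut a chain of finite cost at its visits to $V(I)$. A portion from $u$ to $u'$ is of one of two kinds. It may be a single edge of $K$, whose cost is its length. Otherwise it starts with an edge $uv$ of $\q$, and $u,u'$ lie on a common face of $I$.

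For $u\in V(I)$, let $\hat u=u$ if $u$ is black, and let $\hat u$ be a fixed neighbour of $u$ in $I$ if $u$ is white. In the second case above, we can join $\hat u$ to $\hat u'$ in $K$ as follows: go around the face $u$ of $K$ if $u$ is white, use the diagonal of the common face if needed, and go around the face $u'$ if $u'$ is white. With $\Lambda=\Lambda(u,v)\ge3$, this takes at most $2\Lambda+1$ edges, all within distance $3$ of $u$. Hence $\dn(\hat u,\hat u')\le(2\Lambda+1)\Lambda\le\Lambda^3$, which is the cost of the first step. Summing over the portions proves (ii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fpp}}

Let $c_\nu$ be the constant $\cs$ of this local cost, and let $n=k^2$. Build $\q$ from $K=\kk$ and fillings of law $\PP^K$, and add the marks. The fillings have finite mean size. So, given $K$ and its edge lengths, $\q$ has at most $n$ vertices with probability at least $1/2$ for large $k$. The statement involves only $K$ and its lengths. It is therefore enough to bound its failure probability on the event $|V(\q)|\le n$.

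For distinct $y,z\in V(K)$, root $\q$ at the first edge of a $\da$-geodesic from $y$ to $z$, and take $v_*=z$. By Lemma~\ref{lem:core}(i), this corresponds to a labelled tree with root $y$, root label $0$ and $H=\da(y,z)\le n$. By~\eqref{eq:weight} and~\eqref{eq:tk}, the probability of $(K,\mathbf F)$ is at most $Ck^{5/2}$ times the $\bP_0$-probability of this tree. By Lemma~\ref{lem:core}(iv), a given tree arises from at most $6kn^3$ rooted cores. So, outside a negligible event, (U) and (L) hold for all pairs $(y,z)$.

By (U) and Lemma~\ref{lem:rule}(ii), we have $\dn(y,z)\le(c_\nu+\eps)\da(y,z)+n^\eps$.

For the lower bound, take a $\dn$-geodesic from $y$ to $z$, and suppose that $\da(y,z)\ge n^\eps$. Stop it at its first vertex within distance $10$ of $z$. Up to that vertex it stays at distance at least $9$ from $z$, so Lemma~\ref{lem:rule}(i) applies. By (L), the geodesic contains a vertex $u\ne z$ with
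\[
\dn(u,z)\ge(c_\nu-\eps)\,\da(u,z).
\]
Replace $z$ by $u$ and repeat, until the current endpoint is at $\da$-distance less than $n^\eps$ from $y$. The $\dn$-lengths add up along the geodesic. The triangle inequality for $\da$ then gives $\dn(y,z)\ge(c_\nu-\eps)(\da(y,z)-n^\eps)$. Since $\eps$ is arbitrary, the theorem follows.\qed

\section{Scaling limit of the 3-connected core}\label{sec:core}

\begin{proposition}\label{prop:smooth}
There is $c_0>0$ such that, for every smooth mixture $K_n$ around $m_n$,
\[
\Big(V(K_n),\frac{\da}{c_0m_n^{1/4}},\mu_V\Big)\xrightarrow{(d)}\BS
\qquad\text{and}\qquad\|\mu_V-\mu_E\|\to0\text{ in probability}.
\]
\end{proposition}

\subsection{The case of the core of a quadrangulation}

Work under $\bP^m$, with distances divided by $c'm^{1/4}$. By Lemma~\ref{lem:mixture} and Proposition~\ref{prop:quadcore}, $\q$ has w.h.p.\ a tame core $K$, and $K$ is a smooth mixture around $m/\beta$ with profile $\varphi_0$.

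If a vertex is at distance more than $\eta$ from $I(K)$, then the ball of radius $\eta$ around it lies inside a filling, and so has $\mu_\bullet$-mass $O(m^{-1/4})$. The limit in Proposition~\ref{prop:quad} is compact and its measure has full support, so w.h.p.\ there is no such vertex. Thus every vertex of a filling is within distance $o(1)$ of the ends of the corresponding edge of $K$. Recall also that $d=\da$ on $V(K)$. In particular the spaces $V(K)$ are tight for the Gromov--Hausdorff topology.

Move the inner black vertices and the faces of each filling to the two ends of its edge, half of the mass to each. Apply Lemma~\ref{lem:mass} under $\PP^K$ to each half of the fillings, and transfer the result by~\eqref{eq:split} and~\eqref{eq:domQ}, first for a fixed window. Since $E/k\to\kappa$, we get in probability
\[
\Big\|\mu_\bullet-\frac{\mu_V+\kappa\sigma\mu_E}{\beta}\Big\|\to0,\qquad\|\mu_f-\mu_E\|\to0 .
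\]
As $\|\mu_\bullet-\mu_f\|\to0$ and $\beta=1+\kappa\sigma$, it follows that $\|\mu_V-\mu_E\|\to0$ and $\|\mu_\bullet-\mu_V\|\to0$. By Proposition~\ref{prop:quad}, the conclusions of Proposition~\ref{prop:smooth} hold for this particular mixture, with $c_0=c'\beta^{1/4}$.

\subsection{Proof of Proposition~\ref{prop:smooth}}

We follow the method of~\cite{Stu26}. Equip $V(\kk)$ with the distance $\da/(c_0k^{1/4})$. Let $e_k$ be either $\EE\|\mu_V-\mu_E\|$, or $\EE\,\Theta(V(\kk),\mu_V)-\EE\,\Theta(\BS)$ for a bounded GHP-continuous function $\Theta$. In both cases the sequence $(e_k)$ is bounded. Define
\[
\tilde e_n(u)=e_{\lfloor m_n+um_n^{2/3}\rfloor},
\]
with $e_k=0$ for $k<4$. Fix $u_0\in\mathbb R$, and apply the previous subsection with $m=\lfloor\beta(m_n+u_0m_n^{2/3})\rfloor$. This gives
\[
\int\varphi_0(u-u_0)\,\tilde e_n(u)\,du\longrightarrow0 .
\]
The Fourier transform of $\varphi_0$ has no zero. By Wiener's theorem~\cite[Chapter~9]{Rud}, its translates span a dense subspace of $L^1(\mathbb R)$. The functions $\tilde e_n$ are uniformly bounded, so $\int\varphi\,\tilde e_n\to0$ for every $\varphi\in L^1(\mathbb R)$. Taking for $\varphi$ the profile of $K_n$ proves both claims, since $|V(K_n)|/m_n\to1$ in probability.\qed

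\section{Gromov--Hausdorff--Prokhorov distance between a random planar graph and its 3-connected core}\label{sec:end}

We now prove Theorems~\ref{thm:main} and~\ref{thm:joint}. By Proposition~\ref{prop:graphcore}, it suffices to work along a subsequence on which $K_n$ is a smooth mixture around $\alpha n$; the constants will not depend on the subsequence. With $c_2=c_0\alpha^{1/4}$, Proposition~\ref{prop:smooth} gives
\begin{equation}\label{eq:coreconv}
\Big(V(K_n),\frac{\da}{c_2n^{1/4}},\mu_V\Big)\xrightarrow{(d)}\BS,\qquad\|\mu_V-\mu_E\|\to0\text{ in probability}.
\end{equation}
By (G2), we may assume that $|k-\alpha n|\le Ln^{2/3}$ for a fixed large $L$.

\paragraph{Distances on the core.}
By Lemma~\ref{lem:pole}, Theorem~\ref{thm:fpp} applies to $\nu_\star$. It also applies to the Dirac mass $\delta_1$. Its exceptional event is negligible, so it remains negligible after applying~\eqref{eq:domG} and summing over $k$. The $\da$-diameter of $K_n$ is $O(n^{1/4})$ in probability, by~\eqref{eq:coreconv}. Hence, in probability,
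\[
n^{-1/4}\max_{V(K_n)^2}|\dgr-c_{\nu_\star}\da|\to0,\qquad
n^{-1/4}\max_{V(K_n)^2}|\dgr^{K_n}-c_{\delta_1}\da|\to0 .
\]

\paragraph{Projection of masses.}
Split the vertex pieces into two halves, and group the edge pieces with the first half. Consider an event that involves only one of the two groups and has $\PP^K$-probability $o(1)$, uniformly in $K$. By~\eqref{eq:split} and~\eqref{eq:domG}, summed over the $O(n^{2/3})$ values of $k$, it has probability $o(1)$ for $\cn$.

By Lemma~\ref{lem:diam}, all pieces of $\cn$ thus have diameter at most $n^{1/5}$ w.h.p. Move the vertices of each vertex piece to its root, and those of each edge piece to its two poles, half of the mass to each. This moves points by $o(n^{1/4})$, and it turns $n\mu_n$ into a measure $M_n$ on $V(K_n)$.

Let $\bar s_V$ and $\bar s_E$ be the mean sizes of the two kinds of pieces. By the tightness in~\eqref{eq:coreconv}, we may restrict to maps $K$ to which Lemma~\ref{lem:mass} applies uniformly. Applying it to each group gives
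\[
\|M_n-\bar s_Vk\,\mu_V-\bar s_EE\,\mu_E\|=o(n)\quad\text{in probability}.
\]
Testing against the constant function $1$ shows that $\bar s_Vk+\bar s_EE=n+o(n)$. Together with~\eqref{eq:coreconv}, this yields $\|M_n/n-\mu_V\|\to0$ in probability.

\paragraph{Conclusion.}
Set $c_1=c_{\nu_\star}c_2$ and $c_3=c_{\delta_1}c_2$. We have shown that the GHP distances between the three spaces of Theorem~\ref{thm:joint} tend to $0$ in probability. So that theorem follows from~\eqref{eq:coreconv}, and it contains the first claim of Theorem~\ref{thm:main}.

Finally, the largest connected component of a uniform planar graph has $n-O(1)$ vertices in probability, by (G2). Given its vertex set, when this has more than $n/2$ elements, it is a uniform connected planar graph. The second claim follows from the first.\qed

\section*{Index of notations}
\begin{tabular}{ll}
$\cn$, $K_n$ & uniform connected planar graph, its largest 3-connected component\\
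$\kk$, $\omega$, $t_k$, $\kappa$ & weighted 3-connected map, its edge weight, total weight and edge density\\
$I(K)$, $\da$, $\dn$ & incidence map, its distance, first-passage distance\\
$\mu_V$, $\mu_E$ & uniform and degree-biased measures on $V(K)$\\
$\PP^K$ & law of independent pieces (graphs) or fillings (quadrangulations)\\
$\bP_h$, $\bP^m$, $\qm$ & labelled trees, conditioned trees, weighted quadrangulation\\
$\sigma$, $\chi$, $\beta$ & mean black size and mean face count of a filling, $1+\kappa\sigma$\\
$\f^{(k)}$, $Z_k$, $\cG_k$, $\pi_k$ & forest of $k$-exits, its size, the layers above it, survival probability\\
$X_s$, $Y_s$, $\cs$ & crossing costs from one point and from any point, time constant
\end{tabular}

\end{document}
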